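# The Komlós–Major–Tusnády theorem for martingales, toral automorphisms and hyperbolic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Birkhoff sums of a Hölder function under any ergodic automorphism of the torus, hyperbolic or not, can be coupled with a Brownian motion with almost sure error $O(\log n)$. This rate is optimal. We obtain the same rate for nonuniformly expanding and hyperbolic maps with exponential tails, as conjectured by Cuny, Dedecker, Korepanov and Merlevède, and for Axiom A flows. For unbounded observables in $L^p$ on the torus we obtain the rate $o(n^{1/p})$ for every $p>2$. All results hold for vector-valued observables. They follow from a Komlós–Major–Tusnády theorem for martingales, proved by a new coupling.

## 1. Introduction

A sequence $(S_n)$ in $\mathbb R^d$ satisfies the *almost sure invariance principle* (ASIP) with rate $O(r_n)$ if, on an extension of the probability space, there is a centered, possibly degenerate Brownian motion $B$ with $S_n-B_n=O(r_n)$ almost surely. Rates $o(r_n)$ are defined likewise.

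### Previous results

For iid sums the optimal rates are $O(\log n)$ under an exponential moment and $o(n^{1/p})$ under a $p$-th moment. They are due to Komlós, Major and Tusnády [KMT, Ma]; see Zaitsev [Z] for vectors. For dependent sequences, the best results known to me are the following.

* **Martingales and projective conditions.** The standard tool is the Skorokhod embedding, which cannot go below $n^{1/4}$ [Ki]. Dedecker, Doukhan and Merlevède [DDM] obtain $n^{1/p}$, up to logarithms, for $p\le4$. Gouëzel's spectral method [Gou] gives $n^{1/4+\varepsilon}$.
* **General ergodic toral automorphisms.** Dedecker, Merlevède and Pène [DMP1, DMP2] obtain $n^{1/p}$, up to logarithms, for $p\le4$. Even for smooth observables the best exponent is $1/4$.
* **Processes built from independent variables.** Berkes, Liu and Wu [BLW] obtain $o(n^{1/p})$ for regular functions of iid sequences. Merlevède and Rio [MR] obtain $O(\log n)$ for bounded functions of geometrically ergodic Markov chains, using regeneration. Neither structure is available for non-hyperbolic toral automorphisms.
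* **Maps with exponential tails.** Korepanov [Ko] obtained $o(n^\varepsilon)$. Cuny, Dedecker, Korepanov and Merlevède [CDKM1] improved this to $O(\log^2n)$ for scalar observables. They conjectured $O(\log n)$ for the doubling map, and expected it for all nonuniformly expanding maps with exponential tails.
* **Axiom A flows.** The known exponents are at least $1/4$; see [MN].

### New results

**Theorem A.** *Let $T$ be an ergodic automorphism of $\mathbb T^N$, with Haar measure, and let $2<p\le\infty$. Let $f\in L^p(\mathbb T^N;\mathbb R^d)$ be centered. Suppose that for some $A>2$,*
$$\|f(\cdot+v)-f\|_p\le C\,\big|\log|v|\big|^{-A}\qquad(0<|v|\le1/2).\tag{1}$$
*Then $\sum_{k=1}^nf\circ T^k$ satisfies the ASIP with rate $O(\log n)$ if $p=\infty$, and with rate $o(n^{1/p})$ if $p<\infty$.*

In particular, every Hölder function has rate $O(\log n)$.

The Fourier condition $\sum_{|k|\ge b}|c_k|^q\le C\log^{-\theta}b$ of [DMP1], where $1/p+1/q=1$, implies (1) when $\theta>2q$, by the Hausdorff–Young inequality. So for $p\le4$ we ask for a larger logarithmic exponent than [DMP1, DMP2]. In return, we remove both the logarithmic loss in the rate and the restriction $p\le 4$.

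**Theorem B.** *Let $T$ be a nonuniformly expanding map in the sense of [CDKM1], or a nonuniformly hyperbolic map in the sense of [CDKM2]. Suppose its return time has an exponential moment.*

1. *Birkhoff sums of every centered Hölder function with values in $\mathbb R^d$ satisfy the ASIP with rate $O(\log n)$.*
2. *Let $(\phi_t)$ be a suspension flow over $T$ with Hölder roof $r$, where $\inf r>0$. Let $v$ be a bounded centered observable such that $z\mapsto\int_0^{r(z)}v(z,s)\,ds$ is Hölder. Then $\int_0^tv\circ\phi_s\,ds$ satisfies the ASIP with rate $O(\log t)$.*

Part 1 proves the conjecture of [CDKM1]. It covers the doubling map, Axiom A basic sets with Gibbs measures, and the dispersing billiards and Hénon maps of Young [Y]. Through symbolic dynamics [BR], part 2 covers Hölder observables of Axiom A flows with Gibbs measures. These include geodesic flows on closed negatively curved manifolds.

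**The logarithmic rate is optimal** for every bounded observable with nonzero asymptotic variance. To see this, project on a direction with variance $\sigma^2>0$, and cut $[0,n]$ into windows of length $L=\lceil\varepsilon\log n\rceil$. Almost surely, for large $n$, some window carries a Brownian increment of at least $\sigma\sqrt{L\log n}$. The increment of $S$ on that window is at most $\|f\|_\infty L$. Taking $\varepsilon$ small shows that every coupling satisfies $\liminf_n\max_{k\le n}|S_k-B_k|/\log n>0$.

Theorems A and B rest on two probabilistic results. We write $E_t=E(\,\cdot\mid\mathcal F_t)$, $v^*$ for the transpose, and $v^{\otimes2}=vv^*$. The symbol $|\cdot|$ denotes the Euclidean or operator norm.

**Theorem C.** *Let $M_n=D_1+\dots+D_n$ be a martingale in $\mathbb R^d$, and let $\Sigma$ be positive definite. Suppose there are $c,L>0$ such that almost surely, for all $0\le t<n$,*
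$$E_t\,e^{c|D_{t+1}|}\le L,\qquad\big|E_t(M_n-M_t)^{\otimes2}-(n-t)\Sigma\big|\le L.$$
*Then $M_n$ satisfies the ASIP with rate $O(\log n)$. Moreover, there is $C=C(c,L,\Sigma)$ such that for each $n\ge3$ and $x\ge\log n$ one can construct a Brownian motion $B$ with covariance $\Sigma$ and*
$$P\Big(\max_{k\le n}|M_k-B_k|>Cx\Big)\le2e^{-x}.$$

For the second result, let $\vartheta$ be an invertible probability-preserving map, and let $\mathcal F_t=\vartheta^{-t}\mathcal F_0$ be increasing. Let $X_t=X_0\circ\vartheta^t$ be centered and $\mathbb R^d$-valued. It need not be adapted.

**Theorem D.** *Let $2<p\le\infty$ and $A>2$. Suppose that for all $k\ge1$,*
$$\|X_1-E_kX_1\|_p+\|E_0X_k\|_p\le Ck^{-A},\tag{P1}$$
$$\sup_{j\ge k}\|E_0(X_kX_j^*)-E(X_kX_j^*)\|_{p/2}\le Ck^{-A}.\tag{P2}$$

1. *If $p=\infty$ and $E_0e^{c|X_1|}$ is bounded for some $c>0$, then $S_n=X_1+\dots+X_n$ satisfies the ASIP with rate $O(\log n)$.*
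2. *If $p<\infty$, $X_0\in L^p$, and $\big\|E_0|X_k|^p-E|X_0|^p\big\|_1=O(k^{-\delta})$ for some $\delta>0$, then $S_n$ satisfies the ASIP with rate $o(n^{1/p})$.*

### The method

We turn Lindeberg's replacement method into a coupling of paths. Consider the hybrid path that follows the martingale until time $t$ and is Brownian afterwards. Two consecutive hybrids differ in a single increment, and the two versions of that increment have the same conditional mean and covariance.

We couple consecutive hybrids so that their distance $s$ time units later is of order $1/s$. The total error at time $k$ is then of order $\sum_{t<k}1/(k-t)\approx\log k$. No dyadic construction or local limit theorem is needed, and the iid theorem is not used.

Gaussian smoothing in Lindeberg's method for martingales is classical; see [Bo]. Our one-step coupling uses the innovation process of filtering theory [FKK], applied to the observation process that also underlies Eldan's stochastic localization [E]. The moment condition in Proposition 3 is modelled on Sakhanenko's condition for independent variables.

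## 2. Replacing one increment

Let $\gamma_V$ denote the density of $N(0,V)$. The first lemma changes the initial law of a Brownian motion into a Gaussian law.

**Lemma 1.** *Let $Y_s=U+W_s$, where $U$ is integrable and $W$ is an independent standard Brownian motion. Let $V$ be positive definite and put $V_s=V+sI$. Let $\rho_s$ be the density of $Y_s$ divided by $\gamma_{V_s}$. Then*
$$Y'_s=Y_s-V_s\int_s^\infty V_r^{-1}\,\nabla\log\rho_r(Y_r)\,dr\qquad(s>0),\tag{2}$$
*extended by continuity to $s=0$, is a standard Brownian motion with initial law $N(0,V)$.*

*Proof.* By time inversion, $\eta_u:=uY_{1/u}=uU+\widetilde W_u$, where $\widetilde W$ is a Brownian motion independent of $U$. Put
$$m_u=E(U\mid\eta_v,\ v\le u)=E(U\mid Y_{1/u}),\qquad\beta_u=\eta_u-\int_0^um_v\,dv.$$
In the filtration of $\eta$, the process $\beta$ is a continuous martingale with bracket $uI$. Hence it is a standard Brownian motion.

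Let $G_u=V^{-1}+uI$, and let $\eta'$ be the unique solution of
$$\eta'_u=\beta_u+\int_0^uG_v^{-1}\eta'_v\,dv.$$
The law of $\eta'$ does not depend on the law of $U$. If $U\sim N(0,V)$, then $m_u=G_u^{-1}\eta_u$ and so $\eta'=\eta$. Therefore $Y'_s:=s\eta'_{1/s}$ is in all cases a Brownian motion with initial law $N(0,V)$.

It remains to check (2). Solving the linear equation for $\eta-\eta'$ gives
$$\eta_u-\eta'_u=G_u\int_0^uG_v^{-1}(m_v-G_v^{-1}\eta_v)\,dv.$$
If $p_r$ is the density of $Y_r$, then $m_{1/r}=Y_r+r\nabla\log p_r(Y_r)$. Also $G_{1/r}=V^{-1}V_r/r$, so
$$G_{1/r}^{-1}\eta_{1/r}=Y_r+r\nabla\log\gamma_{V_r}(Y_r).$$
Substituting $u=1/s$ and $v=1/r$ gives (2). ∎

The second lemma shows that the correction is small when two moments match.

**Lemma 2.** *For $h\ge1$ there are $c,C>0$, depending only on $d$ and $h$, with the following property. Let $V$ be symmetric with spectrum in $[\lambda/2,2\lambda]$. Let $D$ be a bounded random vector and $K$ a random symmetric matrix, with*
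$$ED=0,\quad E(D^{\otimes2}+K)=0,\quad|K|\le h,\quad E\big[(1+|D|)^3e^{|D|/\tau}\big]\le\tau.$$
*If $\epsilon:=(1/\lambda+|y|^2/\lambda^2)^{1/2}\le c/\tau$, then $\rho(y)=E\gamma_{V+K}(y-D)/\gamma_V(y)$ satisfies*
$$|\nabla\log\rho(y)|\le C\tau\epsilon^2/\lambda.$$

*Proof.* Since $\tau\ge1$, a small $c$ ensures $|K|\le\lambda/4$. Fix $(D,K)$, and put $w=\epsilon(|D|+|K|^{1/2})$ and $Q_z=(V+z^2K)^{-1}$. Write
$$\gamma_{V+z^2K}(y-zD)/\gamma_V(y)=e^{\phi(z)},\qquad\psi=\nabla_y\phi.$$
Explicitly,
$$\phi(z)=-\tfrac12\operatorname{tr}\log(I+z^2V^{-1}K)-\tfrac12y^*(Q_z-V^{-1})y+zD^*Q_zy-\tfrac{z^2}2D^*Q_zD,$$
$$\psi(z)=-(Q_z-V^{-1})y+zQ_zD.$$

For complex $z$ with $|z|^2|K|\le\lambda/4$ we have
$$|Q_z|\le4/\lambda,\qquad|Q_z-V^{-1}|\le8|z|^2|K|/\lambda^2.$$
This applies on the disc $|z|\le1/(2w)$. There $\phi$ and $\psi$ are holomorphic, with $|\phi|\le C$ and $\lambda\epsilon|\psi|\le C$.

It also applies at $z=1$, where the last term of $\phi$ is nonpositive. For small $c$ we get
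$$\phi(1)\le C(\epsilon^2|K|+\epsilon|D|)\le C+|D|/\tau,\qquad\lambda\epsilon|\psi(1)|\le C(w+w^2).$$

Let $F$ be either $e^\phi$ or $\lambda\epsilon\psi e^\phi$. Then
$$\big|F(1)-F(0)-F'(0)-\tfrac12F''(0)\big|\le Cw^3e^{|D|/\tau}.\tag{3}$$
Indeed, Cauchy's estimates bound the $j$-th Taylor coefficient of $F$ by $C(2w)^j$. If $w\le1/4$, sum the tail of the Taylor series. If $w>1/4$, bound the four terms separately.

The first two $z$-derivatives of $\gamma_{V+z^2K}(y-zD)$ at $0$ are
$$-D\cdot\nabla\gamma_V(y)\qquad\text{and}\qquad\operatorname{tr}\big((D^{\otimes2}+K)\nabla^2\gamma_V(y)\big).$$
Both have mean zero for every $y$. Hence $EF'(0)=EF''(0)=0$ for both choices of $F$. Taking expectations in (3) gives $|\rho(y)-1|\le C\tau\epsilon^3\le1/2$ and $\lambda\epsilon|\nabla\rho(y)|\le C\tau\epsilon^3$. ∎

## 3. The coupling

Consider adapted square-integrable vectors $D_1,\dots,D_n$ and adapted integrable symmetric matrices $H_0,\dots,H_n$. Call $(D,H)$ *balanced* if
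$$E_{t-1}D_t=0,\qquad E_{t-1}\big(D_t^{\otimes2}+H_t-H_{t-1}\big)=I.\tag{4}$$
One may think of $H_t$ as the excess covariance still to come after time $t$. Write $M_t=D_1+\dots+D_t$.

All Brownian motions constructed below are functions of $\mathcal F_n$ and of auxiliary randomness independent of the whole filtration.

**Proposition 3.** *Let $(D,H)$ be balanced, $n\ge3$ and $x\ge\log n$. Suppose that almost surely, for all $t$,*
$$|H_t|\le h,\qquad|D_t|\le\tau x,\qquad E_{t-1}\big[(1+|D_t|)^3e^{|D_t|/\tau}\big]\le\tau.$$
*Then there is a standard Brownian motion $B$, independent of $\mathcal F_0$, such that*
$$P\Big(\max_{k\le n}|M_k-B_k|>C\tau x\Big)\le e^{-x},\qquad C=C(d,h).$$

*Proof.* Put $a=\Lambda\tau^2x$. The constant $\Lambda\ge2h+2$ will be fixed in Step 2.

**Step 1: construction.** For $t=n,n-1,\dots,0$ we construct a path $(Y^t_u)_{u\ge t}$ with the following property:

$(*)$ Given $\mathcal F_t$, the path $Y^t$ is a standard Brownian motion started at time $t$ from $N(M_t,aI+H_t)$.

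Construct $Y^n$ using auxiliary randomness. Suppose $Y^t$ has been constructed, and put
$$V_r=(a+1+r)I+H_{t-1},\qquad K_t=H_t-H_{t-1}-I.$$
Given $\mathcal F_{t-1}$, the process $(Y^t_{t+r}-M_{t-1})_{r\ge0}$ is a Brownian motion whose initial law is a Gaussian mixture. Its density at time $r$, divided by $\gamma_{V_r}$, is
$$\rho_{t,r}(y)=E_{t-1}\gamma_{V_r+K_t}(y-D_t)\big/\gamma_{V_r}(y).$$
Define
$$Y^{t-1}_{t+s}=Y^t_{t+s}-V_s\int_s^\infty V_r^{-1}\,\nabla\log\rho_{t,r}\big(Y^t_{t+r}-M_{t-1}\big)\,dr.\tag{5}$$
Apply Lemma 1 conditionally on $\mathcal F_{t-1}$. It shows that this is a Brownian motion started at time $t$ from $N(M_{t-1},V_0)$. This is the law that $(*)$ prescribes for $Y^{t-1}$ on $[t,\infty)$. Fill in $[t-1,t]$ according to the corresponding conditional Gaussian law, using fresh randomness.

Finally put $B_u=Y^0_u-Y^0_0$. By $(*)$, this is a standard Brownian motion independent of $\mathcal F_0$.

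**Step 2: a first bound.** Let $x_r=x+\log(1+r/a)$. Since $x\ge1$, the function $x_r/(r+a)$ is decreasing in $r$.

Apply $(*)$ and the Gaussian maximal inequality on each range $2^ja\le r+a\le2^{j+1}a$, and sum over $j\ge0$ and $t\le n$. With probability at least $1-e^{-x}/2$,
$$|Y^t_{t+r}-M_t|^2\le C(r+a)x_r\qquad\text{for all }0\le t\le n,\ r\ge0.\tag{6}$$
Here $C$ does not depend on $\Lambda$. We work on this event. Since $|D_t|^2\le ax$,
$$\epsilon_{t,r}^2:=\frac1{r+a}+\frac{|Y^t_{t+r}-M_{t-1}|^2}{(r+a)^2}\le\frac{Cx_r}{r+a}\le\frac{C}{\Lambda\tau^2}.$$
Fix $\Lambda=\Lambda(d,h)$ so large that Lemma 2 applies, with $\lambda=r+a$ and with $2h+1$ in place of $h$. Its moment identities are exactly (4).

For $u\ge t$ write $s=u-t$. Then (5) gives
$$|Y^t_u-Y^{t-1}_u|\le C\tau J_t(u),\qquad J_t(u):=(s+a)\int_s^\infty\frac{\epsilon_{t,r}^2}{(r+a)^2}\,dr\le\frac{Cx_s}{s+a}.\tag{7}$$
Consequently
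$$\Delta:=\max_{t\le n}\sup_{u\ge t}|Y^t_u-Y^0_u|\le C\tau\sup_u\sum_{1\le t\le u\wedge n}J_t(u)<\infty.\tag{8}$$

Summing (7) already gives $\Delta\le C\tau x\log n$. To remove the extra logarithm, we compare every hybrid with the single path $B$.

**Step 3: a second bound.** By (6) and the definition of $\Delta$,
$$|Y^t_{t+r}-M_{t-1}|\le|B_{t+r}-B_t|+2\Delta+C\sqrt{ax}.$$
Hence
$$J_t(u)\le\frac1{s+a}+\frac{C(\Delta^2+ax)}{(s+a)^2}+Cq_t(u),\tag{9}$$
where
$$q_t(u)=(s+a)\int_s^\infty\frac{|B_{t+r}-B_t|^2}{(r+a)^4}\,dr.$$
For integers $k\le2n$ put $\mathcal Q_k=\sum_{t=1}^kq_t(k)$. Since $a\ge1$, we have $\sum_{t\le u}q_t(u)\le2\mathcal Q_{\lfloor u\rfloor}$.

Each $\mathcal Q_k$ is a nonnegative quadratic form in the white noise $dB$. Its trace is
$$E\mathcal Q_k\le d\sum_{s=0}^{k-1}\frac1{s+a}\le Cx.$$
To bound its operator norm, replace $dB$ by $g(v)\,dv$, where $g\in L^2(\mathbb R_+)$ is extended by zero. For $r\ge s=k-t$ we have $[t,t+r]\subset[k-r,k+r]$. Also $\sum_{0\le s\le r}(s+a)\le(r+a)^2$. By Hardy's inequality, the value of the form is at most
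$$\int_0^\infty\Big(\frac1r\int_{k-r}^{k+r}|g|\Big)^2dr\le8\|g\|_2^2.$$

Thus $\mathcal Q_k=\sum_i\lambda_i\xi_i^2$, with independent standard normal $\xi_i$, $0\le\lambda_i\le8$ and $\sum\lambda_i\le Cx$. It follows that $Ee^{\mathcal Q_k/32}\le e^{Cx}$. So, with probability at least $1-e^{-x}/2$,
$$\max_{k\le2n}\mathcal Q_k\le Cx.\tag{10}$$

**Step 4: closing the estimate.** Assume (6) and (10), and let $L\ge2$ be arbitrary.

If $u\ge2n$, then $s\ge n$ in every term of (8), and (7) bounds the sum by $Cx$.

If $u<2n$, then $x_s\le Cx$. By (7), the terms with $s\le La$ contribute at most $Cx\log L$. By (9) and (10), the other terms contribute at most $Cx+C\Delta^2/(La)$.

Therefore $z=\Delta/(\tau x)$ satisfies
$$z\le C\big(\log L+z^2/L\big)\qquad\text{for every }L\ge2.$$
This is a pathwise statement, so we may take $L=2+z^2$. We get $z\le C\log(2+z^2)+C$. Since $z$ is finite, $z\le C$. Finally, by (6),
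$$|M_k-B_k|\le|M_k-Y^k_k|+\Delta+|Y^0_0|\le C\tau x.\qquad∎$$

## 4. Truncation and proof of Theorem C

**Proposition 4.** *Let $(D,H)$ be balanced. Let $n\ge3$, $x\ge\log n$, $h,\tau\ge1$ and $0<\ell\le\tau x$. Let $\mathcal E$ be the event that for some $t\le n$,*
$$E_{t-1}\big[|D_t|^3e^{|D_t|/\tau};\,|D_t|\le\ell\big]>\tau.\tag{11}$$
*There is a standard Brownian motion $B$, independent of $\mathcal F_0$, such that with $C=C(d,h)$,*
$$P\Big(\max_{k\le n}|M_k-B_k|>C\tau x\Big)\le e^{-x}+P(\mathcal E)+2\sum_{t=0}^nE\big[|H_t|;|H_t|>h\big]+\sum_{t=1}^n\frac{E\big[|D_t|^2;|D_t|>\ell\big]}{(\tau x)^2}.\tag{12}$$

*Proof.* Let $\bar D_t$ be $D_t1_{|D_t|\le\ell}$ minus its conditional mean. Put
$$v_t=E_{t-1}\big[|D_t|^2;|D_t|>\ell\big],\qquad\Gamma_t=E_{t-1}D_t^{\otimes2}-E_{t-1}\bar D_t^{\otimes2}.$$
Then $\Gamma_t\ge0$ and $\operatorname{tr}\Gamma_t\le2v_t$. Adjoin to the filtration, at time $t$, a fresh vector $\zeta_t$ of independent uniform signs. Set
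$$D'_t=\bar D_t+\Gamma_t^{1/2}\zeta_t,\qquad H'_t=H_t1_{|H_t|\le h}+\sum_{s=1}^tE_{s-1}\big[H_s;|H_s|>h\big].$$

Let $\sigma$ be the first $t\ge1$ at which one of the following holds:

* the inequality (11);
* $|H_{t-1}|>h$;
* $\sum_{s=1}^tE_{s-1}[|H_s|;|H_s|>h]>h$.

Then $\{\sigma\le t\}\in\mathcal F_{t-1}$. By Markov's inequality, $P(\sigma\le n)$ is at most the sum of the two middle terms in (12). For $t\ge\sigma$, redefine $D'_t=\zeta_t$ and $H'_t=H'_{t-1}$.

The pair $(D',H')$ is balanced, and $|H'_t|\le2h$. For $t<\sigma$, (4) gives $E_{t-1}|D_t|^2\le d(1+3h)$, and hence $|D'_t|\le|D_t|1_{|D_t|\le\ell}+C$. So Proposition 3 applies to $(D',H')$, with $2h$ and $C\tau$ in place of $h$ and $\tau$.

Finally, the martingale $\sum_{t\le k}(D_t-D'_t)1_{t<\sigma}$ has second moment at most $3\sum_tEv_t$. By Kolmogorov's inequality, the probability that its norm ever exceeds $2\tau x$ is at most the last term of (12). ∎

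**Concatenation.** Apply Proposition 4 on consecutive time blocks $(n_j,n_{j+1}]$, with independent auxiliary randomness. The $j$-th Brownian motion is independent of the $\sigma$-field generated by $\mathcal F_{n_j}$ and the earlier auxiliary variables. That $\sigma$-field determines all earlier Brownian motions. So the pieces are independent, and they concatenate to a Brownian motion.

**Proof of Theorem C.** After a linear change of variables, $\Sigma=I$. For fixed $n$, put
$$H_t=E_t(M_n-M_t)^{\otimes2}-(n-t)I.$$
Then $(D,H)$ is balanced and $|H_t|\le L$. In Proposition 4 take $h=L$ and $\ell=\tau x$, where $\tau$ is a large constant. The two middle terms of (12) vanish. The last term is at most $Cne^{-c\tau x/2}\le e^{-x}$. This proves the inequality.

For the ASIP, concatenate with $n_j=2^{2^j}$, taking $x=\log n_{j+1}$ on the $j$-th block. By Borel–Cantelli, the error up to time $n\in(n_j,n_{j+1}]$ is almost surely $O(\sum_{i\le j+1}2^i)=O(\log n)$. ∎

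## 5. Proof of Theorem D

### 5.1 Reduction to a balanced pair

We use Gordin's decomposition [Gor]. Put $P_t=E_t-E_{t-1}$ and
$$D_t=\sum_{i\in\mathbb Z}P_tX_i,\qquad g_t=\sum_{i>t}E_tX_i-\sum_{i\le t}(X_i-E_tX_i).$$
By (P1) these series converge, $g_t\in L^p$, and $X_t=D_t+g_{t-1}-g_t$. If $p=\infty$ then $g_n=O(1)$. If $p<\infty$ then $g_n=o(n^{1/p})$ almost surely. So it suffices to approximate $M_n=D_1+\dots+D_n$. Put $\Sigma=ED_1^{\otimes2}$.

Let $c_{ij}=\operatorname{Cov}(X_i,X_j\mid\mathcal F_0)$. We claim that
$$\|c_{ij}-Ec_{ij}\|_{p/2}\le C(1+|i|+|j|)^{-A}.\tag{13}$$
Assume $i\le j$. We use Hölder's inequality when $p<\infty$. When $p=\infty$ we use instead that $E_0|X_k|$ for $k\ge1$, and $E_0|X_k-E_0X_k|$ for all $k$, are uniformly bounded.

* If $i\le0$, then (P1) gives $\|c_{ij}\|_{p/2}\le C(1+|i|)^{-A}$.
* If $i\ge1$, then (P1) and (P2) give $\|c_{ij}-Ec_{ij}\|_{p/2}\le Ci^{-A}$.
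* If $j>i^+=\max(i,0)$, take $l=\lfloor(i^++j)/2\rfloor$ and write
$$c_{ij}=E_0\big[(X_i-E_lX_i)X_j^*\big]+E_0\big[(E_lX_i-E_0X_i)(E_lX_j)^*\big].$$
Without using (P2), this gives
$$\|c_{ij}\|_{p/2}\le C(j-i^+)^{-A}.\tag{14}$$

Together these bounds prove (13). Since $A>2$, the series
$$H_0=\sum_{i,j\in\mathbb Z}(c_{ij}-Ec_{ij})$$
converges absolutely in $L^{p/2}$. Put $H_t=H_0\circ\vartheta^t$.

For $Z=\sum_{|i|\le J}X_i$, the law of total covariance reads
$$\operatorname{Cov}(Z\mid\mathcal F_0)=E_0\operatorname{Cov}(Z\mid\mathcal F_1)+E_0(P_1Z)^{\otimes2}.$$
Subtract expectations and let $J\to\infty$. We obtain
$$H_0=E_0H_1+E_0D_1^{\otimes2}-\Sigma.$$
Almost surely $D_t$ lies in the range of $\Sigma$. If $\Sigma=0$ there is nothing to prove. Otherwise project on that range and normalize. We may thus assume $\Sigma=I$, so that $(D,H)$ is balanced.

If $p=\infty$, then $|D_t|\le|X_t|+C$, and
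$$E_t(M_n-M_t)^{\otimes2}-(n-t)I=H_t-E_tH_n$$
is bounded. Theorem C now proves part 1.

### 5.2 Two estimates for finite $p$

Put $R_t=|D_t|+|H_t|^{1/2}\in L^p$. The first estimate is that, for some $\delta_1\in(0,1)$,
$$E\Big(E_0\sum_{t=1}^mR_t^p-m^{p/2}\Big)_+\le Cm^{1-\delta_1}.\tag{15}$$
To prove it, truncate the series defining $D_t$ and $H_t$ to indices within distance $J$ of $t$. By (P1), (13) and the conditional Jensen inequality, for $t\ge1$,
$$E_0R_t^p\le CJ^p\Big(1+\sum_{|i|\le J}E_0|X_{t+i}|^p\Big)+e_t,\qquad e_t\ge0,\quad Ee_t\le CJ^{2-A}.$$
We may assume $\delta<1$. For $J\le m$, the hypothesis of part 2 then bounds $E_0\sum_{t=1}^mR_t^p$ by $CJ^{p+1}m$ plus a nonnegative variable of mean at most
$$CJ^{p+1}(J+m^{1-\delta})+CmJ^{2-A}.$$
Taking $J$ to be a small power of $m$ proves (15), because $p>2$ and $A>2$.

For the second estimate, let $\Psi$ be convex and increasing, with $\Psi(0)=0$ and $\Psi(2u)\le c_\Psi\Psi(u)$. Then
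$$E_0\Psi\Big(\max_{k\le m}|M_k|^2\Big)\le C\Big(\Psi(m)+\sum_{t=1}^mE_0\Psi(R_t^2)\Big),\qquad C=C(d,c_\Psi).\tag{16}$$
Indeed, put $[M]_t=\sum_{s\le t}|D_s|^2$. The Burkholder–Davis–Gundy inequality bounds the left side by $CE_0\Psi([M]_m)$. The Garsia–Neveu lemma states that this is at most $CE_0\Psi(Y)$ whenever
$$E_t\big([M]_m-[M]_{t-1}\big)\le E_tY\qquad(1\le t\le m).$$
See [LLP] for both inequalities. By (4), the left side of the last display equals
$$|D_t|^2+d(m-t)+\operatorname{tr}(H_t-E_tH_m).$$
So we may take $Y=C(m+\max_{1\le t\le m}R_t^2)$, and (16) follows.

### 5.3 Proof of part 2

Fix $\eta\in(0,1)$. Let $n=2^j$ be large and $b=n^{1/p}$. Let $m$ be a power of $2$ with $b/\sqrt m\asymp n^\kappa$. Here $\kappa>0$ is fixed so small that $n^{p\kappa}m^{-\delta_1}=O(n^{-\kappa})$. Note that $m^{p/2}\asymp n^{1-p\kappa}$.

The pair
$$\widetilde D_i=\frac{M_{im}-M_{(i-1)m}}{\sqrt m},\qquad\widetilde H_i=\frac{H_{im}}m\qquad(i\le n/m)$$
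is balanced for the filtration $(\mathcal F_{im})$. Put $q=\min(p,3)$ and $\beta=(q-2)\kappa/2$. Apply Proposition 4 with
$$h=1,\qquad x=\log n,\qquad\tau=\frac{\eta b}{x\sqrt m},\qquad\ell=\beta\tau x.$$
We check that each term of (12) is summable in $j$. The first equals $1/n$.

*Second term.* Use (15), and (16) with $\Psi(u)=u^{p/2}$. Outside an event of probability $C(n/m)m^{1-\delta_1-p/2}=O(n^{-\kappa})$, all conditional $p$-th moments of the $\widetilde D_i$ are bounded by a constant. In that case the left side of (11) is at most
$$C\ell^{3-q}n^\beta\le Cn^{\kappa-\beta},$$
which is less than $\tau$ for large $n$.

*Third term.* It is at most $C(n/m)m^{-p/2}E|H_0|^{p/2}=O(n^{-\kappa})$.

*Fourth term.* Fix $s>\max(p/2,1/\kappa)$. Let $\Psi(u)=u^s$ for $u\le1$, and $\Psi(u)=1+s(u-1)$ for $u\ge1$. By (16), applied to $\Psi(\cdot/b^2)$, the term is at most
$$C_\eta\frac nm\,E\Psi\Big(\max_{k\le m}|M_k|^2/b^2\Big)\le C_\eta\Big(n^{1-2\kappa s}+nE\Psi(R_1^2/b^2)\Big).\tag{17}$$
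This is summable, since $2<p<2s$ implies $\sum_j2^j\Psi(R^22^{-2j/p})\le CR^p$ for every $R\ge0$.

The bound (17) also controls the probability that $M$ oscillates by more than $\eta b$ inside one of the blocks of length $m$. The same event for the Brownian motion has probability at most $Cn\exp(-c\eta^2n^{2\kappa})$.

Undoing the scaling, we have couplings such that
$$\sum_jP\Big(\max_{k\le2^j}|M_k-B_k|>C\eta\,2^{j/p}\Big)<\infty,$$
with $C$ independent of $\eta$. By a diagonal argument, the same holds for some sequence $\eta_j\to0$ in place of $\eta$. Use these couplings on the blocks $(2^j,2^{j+1}]$, concatenate, and apply Borel–Cantelli. The error is $o(n^{1/p})$ almost surely. ∎

## 6. Proof of Theorem A

In place of the partitions used in [DMP1], we generate a filtration by random translations in the unstable direction. This gives estimates that are uniform in the past.

**The filtration.** Identify $T$ with its integer matrix. Let $E^u$ be its spectral subspace for the eigenvalues of modulus greater than $1$. No eigenvalue is a root of unity, so $E^u\ne0$ by Kronecker's theorem. Fix $\alpha<1$ such that $|T^{-k}v|\le C\alpha^k|v|$ for $v\in E^u$ and $k\ge0$.

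Let $\omega_t$ be iid and uniform on a cube in $E^u$. Haar measure is stationary for the Markov chain $y_t=Ty_{t-1}+\omega_t$ on $\mathbb T^N$. Take the two-sided stationary version, and put
$$\mathcal F_t=\sigma(y_s,\omega_s:s\le t),\qquad z_t=y_t+\sum_{j\ge1}T^{-j}\omega_{t+j}.$$
The series is independent of $y_t$, so $z_t$ is Haar distributed. Moreover $z_{t+1}=Tz_t$. Hence $X_t=f(z_t)$ has the law of the process $(f\circ T^t)$. We verify the hypotheses of Theorem D.

**Characters.** Katznelson's lemma [Ka, Lemma 3] says the following. Suppose $\mathbb R^N=V\oplus V'$ is invariant under an integer matrix, the two restrictions have no common eigenvalue, and $V\cap\mathbb Z^N=\{0\}$. Then $\operatorname{dist}(\xi,V)\ge c|\xi|^{-N}$ for all $\xi\in\mathbb Z^N\setminus\{0\}$.

Apply it to $T^*$ and $V=(E^u)^\perp$, which is the spectral subspace of $T^*$ for the eigenvalues of modulus at most $1$. A nonzero integer vector in $V$ would generate a rational invariant subspace of $V$. By Kronecker's theorem, the eigenvalues on that subspace would be roots of unity. So there is no such vector.

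It follows that the linear form $v\mapsto\xi\cdot T^{k-1}v$ on $E^u$ has norm at least $c\alpha^{-k}|\xi|^{-N}$. Now
$$z_k=T^ky_0+\sum_{j\ge1}T^{k-j}\omega_j.$$
The Fourier transform of the uniform law on a cube is bounded by a constant times the inverse of the frequency. Keeping only the factor $j=1$, we get
$$\big|E_0e^{2\pi i\xi\cdot z_k}\big|\le C\alpha^k|\xi|^N\qquad(k\ge1,\ \xi\in\mathbb Z^N\setminus\{0\}).\tag{18}$$

**Condition (P1).** We have $z_1=z'+e$, where $z'$ is $\mathcal F_k$-measurable and Haar distributed, $e$ is independent of $\mathcal F_k$, and $|e|\le C\alpha^k$. By (1),
$$\|X_1-E_kX_1\|_p\le2\|f(z'+e)-f(z')\|_p\le Ck^{-A}.$$

Fix a small $\varepsilon>0$. Let $f_L$ be the Fejér mean of $f$ of order $L=\lceil e^{\varepsilon k}\rceil$. The Fejér kernel has mass $O(L^{-1/2})$ outside the ball of radius $L^{-1/2}$. Hence (1) gives
$$\|f-f_L\|_p\le Ck^{-A},\qquad\|f_L\|_p\le\|f\|_p.\tag{19}$$
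By (18), $|E_0f_L(z_k)|\le CL^{2N}\alpha^k$. For small $\varepsilon$ this is exponentially small in $k$. This proves (P1).

**Condition (P2).** For $j>(1+\varepsilon)k$, the required bound follows from (14) and (P1).

For $k\le j\le(1+\varepsilon)k$, replace $f$ by $f_L$. By (19), this costs $Ck^{-A}$ in $L^{p/2}$. The function $f_L\,(f_L\circ T^{j-k})^*$ is a sum of $O(L^{2N})$ characters, with bounded coefficients and frequencies at most $CL|T|^{\varepsilon k}$. By (18), its conditional expectation at $z_k$ differs from its mean by at most
$$CL^{3N}|T|^{N\varepsilon k}\alpha^k.$$
For small $\varepsilon$ this is exponentially small in $k$.

**The remaining hypotheses.** If $p=\infty$, then $X_1$ is bounded. If $p<\infty$, Hölder's inequality shows that $|f|^p$ satisfies (1) in $L^1$. The same Fejér argument in $L^1$ gives $\|E_0|X_k|^p-E|X_0|^p\|_1\le Ck^{-A}$. Theorem D now proves Theorem A. ∎

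## 7. Proof of Theorem B

### 7.1 Time changes preserve the logarithmic rate

The following lemma is related to the treatment of regeneration times in [MR].

**Lemma 5.** *Let $F_i\in\mathbb R^d$ and $L_i>0$ be random, and let $\bar L>0$ be a constant. Suppose the partial sums of $(F_i,L_i-\bar L)$ satisfy the ASIP with rate $O(\log n)$. Put $N(t)=\max\{n:L_1+\dots+L_n\le t\}$. Then $\sum_{i\le N(n)}F_i$ satisfies the ASIP with rate $O(\log n)$.*

*Proof.* Let $(W,\beta)$ be the approximating Brownian motion. Put
$$\Theta_t=\inf\{s:\bar Ls+\beta_s=t\}.$$
Almost surely, $N(t)\sim\Theta_t\sim t/\bar L$ and $L_n=O(\log n)$. Hence $\bar LN(t)+\beta_{N(t)}=t+O(\log t)$.

Almost surely, for large $t$ and all $u,v\le2t/\bar L$,
$$|W_u-W_v|+|\beta_u-\beta_v|\le C\sqrt{(1+|u-v|)\log t}.$$
So $e=|N(t)-\Theta_t|$ satisfies $\bar Le\le C\log t+C\sqrt{(1+e)\log t}$, which forces $e=O(\log t)$. Therefore
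$$\sum_{i\le N(n)}F_i=W_{\Theta_n}+O(\log n).$$
By the strong Markov property, $(W_{\Theta_n})$ is a random walk with iid steps. Since $\Theta_1$ has an exponential moment, the steps are centered and have an exponential moment. Apply Theorem C on the range of their covariance. ∎

### 7.2 Maps

We use the following representation, from [Ko], [CDKM1, §2.2] and [CDKM2, §2]. The system is a measure-preserving factor of a tower
$$\{(w,l):w\in\mathcal A^{\mathbb Z},\ 0\le l<h(w_0)\}$$
over a Bernoulli shift on a countable alphabet $\mathcal A$. The height $h(w_0)$ has an exponential moment. If $w_j=w'_j$ for $|j|\le k$, then the images of $(w,l)$ and $(w',l)$ are exponentially close in $k$, uniformly in $l$.

Let $\Phi(w)$ be the sum of the observable along the column over $w$. For some $\alpha<1$,
$$|\Phi(w)|\le Ch(w_0),\qquad|\Phi(w)-\Phi(w')|\le Ch(w_0)\alpha^k\quad\text{if }w_j=w'_j\text{ for }|j|\le k.\tag{20}$$
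We extend $\Phi$ by continuity to all sequences. Write $\Phi_j$ for its $j$-th shift, and $h_j=h(w_j)$.

Under the tower measure, $w_1,w_2,\dots$ are iid. Discarding the initial partial column changes the Birkhoff sums by an almost surely bounded amount. By (20), changing $(w_j)_{j\le0}$ alters $\sum_{j=1}^n\Phi_j$ by at most $C\sum_{j\ge1}h_j\alpha^j<\infty$. So we may choose the past freely.

The factor $h(w_0)$ in (20) prevents a direct application of Theorem D. We remove it by grouping letters into words. Put
$$u_t=\sum_{j=1}^th_j\alpha^{t-j},\qquad K=\frac{2Eh_1}{1-\alpha},\qquad\nu=\min\{t\ge1:u_t\le K\}.$$
Since $\sum_{t\le n}u_t\le(1-\alpha)^{-1}\sum_{t\le n}h_t$, the event $\{\nu>n\}$ implies $\sum_{t\le n}h_t>2nEh_1$. Hence
$$P\big(h_1+\dots+h_\nu>2nEh_1\big)\le P\big(h_1+\dots+h_n>2nEh_1\big)\le e^{-cn}.$$
So $h_1+\dots+h_\nu$ has an exponential moment.

Repeating this stopping rule cuts $w_1w_2\dots$ into iid words $v_1,v_2,\dots$. Choose the past to be the concatenation of further independent copies $\dots,v_{-1},v_0$. Let $F_i$ and $L_i$ be the sums of $\Phi_j$ and $h_j$ over the letters of $v_i$. Put $\mathcal F_t=\sigma(v_i:i\le t)$.

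The sequence $(F_i,L_i)$ is stationary and ergodic, and $|F_i|\le CL_i$. The observable is centered, so the ergodic theorem gives $EF_i=0$. By (20):

* changing the words after $v_k$ alters $F_1$ by at most $Cu_\nu\alpha^{k-1}\le CK\alpha^{k-1}$;
* changing the words before $v_1$ alters $F_j$ by at most $CL_j\alpha^{j-1}$, for $j\ge1$.

The $L_j$ with $j\ge1$ are independent of $\mathcal F_0$ and have an exponential moment. It follows that $X_i=(F_i,L_i-EL_i)$ satisfies (P1) and (P2) for $p=\infty$, with exponential decay. It also follows that $E_0e^{c|X_1|}$ is bounded for small $c$.

By Theorem D and Lemma 5, $\sum_{i\le N(n)}F_i$ satisfies the ASIP with rate $O(\log n)$. It differs from the $n$-th Birkhoff sum by $O(1+L_{N(n)+1})=O(\log n)$ almost surely. This proves part 1.

### 7.3 Flows

Let $\mu$ be the invariant measure of the base, and $\bar r=\int r\,d\mu$. Apply part 1 to the centered Hölder function
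$$z\mapsto\Big(\int_0^{r(z)}v(z,s)\,ds,\ r(z)-\bar r\Big),$$
and then apply Lemma 5. This proves the ASIP for the flow started at $(z,0)$ with $z\sim\mu$. Since $v$ and $r$ are bounded, the initial height and the passage to noninteger times do not affect the rate.

Under the invariant measure of the flow, $z$ has density $r/\bar r$ with respect to $\mu$. Reweight the coupling by this density. The almost sure error bound persists. The new law of the sequence of unit Brownian increments is absolutely continuous with respect to the iid Gaussian law, so the two laws agree on the tail $\sigma$-field.

By Goldstein's theorem [Gol], two sequences whose laws agree on the tail $\sigma$-field can be coupled so that they eventually coincide. Replacing the increments in this way adds an almost surely bounded error. ∎

## References

* [BLW] I. Berkes, W. Liu, W. B. Wu, *Komlós–Major–Tusnády approximation under dependence*, Ann. Probab. 42 (2014).
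* [Bo] E. Bolthausen, *Exact convergence rates in some martingale central limit theorems*, Ann. Probab. 10 (1982).
* [BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).
* [CDKM1] C. Cuny, J. Dedecker, A. Korepanov, F. Merlevède, *Rates in almost sure invariance principle for quickly mixing dynamical systems*, arXiv:1811.09094.
* [CDKM2] C. Cuny, J. Dedecker, A. Korepanov, F. Merlevède, *Rates in almost sure invariance principle for nonuniformly hyperbolic maps*, arXiv:2307.12714.
* [DDM] J. Dedecker, P. Doukhan, F. Merlevède, *Rates of convergence in the strong invariance principle under projective criteria*, Electron. J. Probab. 17 (2012).
* [DMP1] J. Dedecker, F. Merlevède, F. Pène, *Rates of convergence in the strong invariance principle for non adapted sequences. Application to ergodic automorphisms of the torus*, arXiv:1205.7022.
* [DMP2] J. Dedecker, F. Merlevède, F. Pène, *Rates in the strong invariance principle for ergodic automorphisms of the torus*, arXiv:1206.4336.
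* [E] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
* [FKK] M. Fujisaki, G. Kallianpur, H. Kunita, *Stochastic differential equations for the non linear filtering problem*, Osaka J. Math. 9 (1972).
* [Gol] S. Goldstein, *Maximal coupling*, Z. Wahrsch. Verw. Gebiete 46 (1979).
* [Gor] M. I. Gordin, *The central limit theorem for stationary processes*, Dokl. Akad. Nauk SSSR 188 (1969).
* [Gou] S. Gouëzel, *Almost sure invariance principle for dynamical systems by spectral methods*, Ann. Probab. 38 (2010).
* [Ka] Y. Katznelson, *Ergodic automorphisms of $T^n$ are Bernoulli shifts*, Israel J. Math. 10 (1971).
* [Ki] J. Kiefer, *On the deviations in the Skorokhod–Strassen approximation scheme*, Z. Wahrsch. Verw. Gebiete 13 (1969).
* [KMT] J. Komlós, P. Major, G. Tusnády, *An approximation of partial sums of independent RV's, and the sample DF, I, II*, Z. Wahrsch. Verw. Gebiete 32 (1975), 34 (1976).
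* [Ko] A. Korepanov, *Rates in almost sure invariance principle for dynamical systems with some hyperbolicity*, arXiv:1703.09176.
* [LLP] E. Lenglart, D. Lépingle, M. Pratelli, *Présentation unifiée de certaines inégalités de la théorie des martingales*, Séminaire de Probabilités XIV (1980).
* [Ma] P. Major, *The approximation of partial sums of independent RV's*, Z. Wahrsch. Verw. Gebiete 35 (1976).
* [MN] I. Melbourne, M. Nicol, *A vector-valued almost sure invariance principle for hyperbolic dynamical systems*, Ann. Probab. 37 (2009).
* [MR] F. Merlevède, E. Rio, *Strong approximation for additive functionals of geometrically ergodic Markov chains*, Electron. J. Probab. 20 (2015).
* [Y] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).
* [Z] A. Yu. Zaitsev, *Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments*, ESAIM Probab. Statist. 2 (1998).
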